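\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\X}{\mathbb X}
\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}\newcommand{\cE}{\mathcal E}\newcommand{\cS}{\mathcal S}\newcommand{\cI}{\mathcal I}\newcommand{\cZ}{\mathcal Z}\newcommand{\cC}{\mathcal C}
\newcommand{\sT}{\mathsf T}\newcommand{\sR}{\mathsf R}\newcommand{\sJ}{\mathsf J}\newcommand{\sP}{\mathsf P}\newcommand{\sD}{\mathsf D}\newcommand{\sq}{\mathsf q}\newcommand{\sh}{\mathsf h}\newcommand{\sg}{\mathsf g}
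\newcommand{\bG}{\mathbf G}\newcommand{\bX}{\mathbf X}
\newcommand{\ii}{\mathrm i}\newcommand{\dd}{\mathrm d}\newcommand{\e}{\varepsilon}\newcommand{\HS}{\mathrm{HS}}\newcommand{\bg}{\bar\gamma}
\DeclareMathOperator{\tr}{Tr}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Ohm's law and universal transmission statistics for the block Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the block Anderson model on $\Z^d$, $d\ge3$, with real symmetric $N\times N$ blocks, a deterministic coupling matrix $A$, and an on-site potential with a Cauchy component. The Anderson model with Cauchy potential is the case $N=1$. We study transmission through a wide slab as its thickness tends to infinity, with all parameters of the model fixed. At every energy and every disorder strength, we prove that the conductance obeys Ohm's law with a conductivity $\sigma\in[0,\infty)$, and that the shot noise obeys the same law with constant $\sigma/3$. Thus the Fano factor is exactly $1/3$ in the whole conducting phase, however close the energy is to a mobility edge. For large GOE blocks with $\|A\|\le N^{-\delta}$ and $\|A\|_{\HS}\ge N^{\delta}$, we prove that $\sigma>0$, compute it to leading order, and show that the transmission eigenvalues follow Dorokhov's bimodal law. The main new tool is an exact supermartingale property of the generating function of the transmission eigenvalues.
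\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Anderson model \cite{And} in dimensions $d\ge3$ is expected to have an insulating and a metallic phase, separated by mobility edges. Localization at strong disorder and at extreme energies has long been known \cite{FS,AM}. Progress on the metallic side is recent. A preprint of OpenAI \cite{OAI} obtains an interval of absolutely continuous spectrum at fixed weak disorder, and leaves transport aside. Diffusion has been derived up to times that are polynomial in the inverse disorder \cite{ESY,BDH,Fu}. For random band matrices and block models, delocalization is known when the block size grows with the volume \cite{YY,DYYY}.

Fan, Stone, Yang and Yin \cite{FSYY}, building on \cite{SYY}, studied a fixed number of Wigner blocks coupled by a deterministic matrix $A$. They found that an eigenvector at distance $\kappa_E$ from the spectral edge spreads over all blocks when $\|A\|_{\HS}^2\kappa_E\gg1$, and stays in one block when $\|A\|_{\HS}^2\kappa_E\ll1$. This raises the question of what the delocalized phase is when infinitely many blocks of fixed size are coupled. Is it a metal, and does it conduct in a universal way?

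Physics gives a precise answer in terms of the transmission eigenvalues $T_j\in[0,1]$ of a sample of length $L$ placed between two leads. First, the conductance $\sum_jT_j$ should be proportional to the cross-section and to $1/L$. Second, the shot noise $\sum_jT_j(1-T_j)$ should be one third of the conductance \cite{BB,Nag}. Third, the $T_j$ should have a density proportional to $1/(T\sqrt{1-T})$ \cite{Dor}. By the last law, a definite fraction of the current passes through almost perfectly open channels, although the average transmission is of order $1/L$. Nazarov \cite{Naz} argued that these laws hold in any geometry when the mean free path is much larger than the wavelength; see \cite{Bee} for a review. The rigorous derivations of such scaling theories that we know concern quasi-one-dimensional wires in a weak coupling limit, as in \cite{BBD}. To our knowledge, the second and third laws have not been proved for any lattice Hamiltonian with fixed disorder.

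\subsection{Overview of the main results}
We consider real symmetric block Anderson models on $\Z^d$, $d\ge3$, whose diagonal entries contain an independent Cauchy variable of fixed width $\lambda>0$, which may be arbitrarily small.
\begin{itemize}
\item \textbf{All energies} (Theorem \ref{thm1}). Ohm's law holds with some conductivity $\sigma(E)\in[0,\infty)$, and the shot noise converges to $\sigma(E)/3$. There is no small parameter in this statement. It covers the Anderson model with Cauchy potential \cite{Llo} at any disorder, including the strongly scattering region near a mobility edge, where semiclassical derivations do not apply.
\item \textbf{Delocalized phase} (Theorem \ref{thm2}). For GOE blocks of large fixed size, coupled above the threshold of \cite{FSYY}, the conductivity is positive and Dorokhov's law holds. For small $\lambda$ and $|E|<2$ one has $\sigma(E)\approx(4-E^2)\|A\|_{\HS}^2$. So the parameter that drives the transition in \cite{FSYY} is the conductivity of the infinite system.
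\end{itemize}
Both the Cauchy component and the real symmetry are used in an essential way. We prove $\sigma>0$ and the full bimodal law only under the assumptions of Theorem \ref{thm2}. We do not show that $\sigma$ vanishes continuously at a mobility edge.

\subsection*{Organization of the remaining text}
Section \ref{sec:main} states the results and explains the method. Section \ref{sec:all} proves Theorem \ref{thm1}. Sections \ref{sec:close} and \ref{sec:msa} develop a multi-scale analysis of the delocalized phase, and Section \ref{sec:dor} deduces Theorem \ref{thm2}. The initial scale is treated in Appendix \ref{app}.

\subsection*{Notations}
A site is a pair $x=(a,i)$, where $a$ is a block and $1\le i\le N$. We write $|x-y|$ for the sup-distance between the blocks of $x$ and $y$, and $B(x,r)$ for the set of sites within distance $r$ of $x$. The gradient $\nabla$ refers to the graph joining all sites in equal or adjacent blocks, and $\nabla_1f(a,i)=f(a+e_1,i)-f(a,i)$. Functions are identified with diagonal matrices. In Section \ref{sec:all} the constants $C,c$ may depend on the model. From Section \ref{sec:close} on they do not depend on $N$ or $A$, and an exponent $C$, as in $\rho^C$, depends only on $d$.

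\section{Main results}\label{sec:main}

\subsection{The model and main results}
\begin{assumption}\label{ass}
Let $d\ge3$, $N\ge1$, $\lambda>0$, and let $A$ be a real $N\times N$ matrix. On $\ell^2(\Z^d)\otimes\C^N$ let
\[
H=\Lambda+\textstyle\bigoplus_aW_a+V .
\]
The only nonzero blocks of $\Lambda$ are $\Lambda_{a,a+e_j}=A$ and $\Lambda_{a+e_j,a}=A^\top$. The $W_a$ are i.i.d.\ real symmetric matrices. The diagonal matrix $V$ is independent of them and has i.i.d.\ entries with density $\lambda/(\pi(v^2+\lambda^2))$.
\end{assumption}

Let $h_L=\lceil\log^2L\rceil$, and restrict $H$ to the cylinder $\{-h_L,\dots,L+h_L\}\times(\Z/M\Z)^{d-1}$. In the two \emph{leads} $\{a_1\le0\}$ and $\{a_1\ge L\}$, replace $V$ by the absorbing potential $-\ii\lambda$. Let $G$ be the Green's function of this operator at the real energy $E$. The \emph{transmission matrix} $\mathsf t$ is $2\ii\lambda$ times the block of $G$ between the two leads. It is a block of a unitary matrix, so the eigenvalues $T_j$ of $\mathsf t^*\mathsf t$ lie in $[0,1]$. In both theorems $M=L^3$ and $L\to\infty$.

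\begin{theorem}[All energies]\label{thm1}
Under Assumption \ref{ass}, for every $E\in\R$ there is $\sigma(E)\in[0,\infty)$ such that, in $L^2(\mathbb P)$,
\[
\frac{L}{M^{d-1}}\sum_jT_j\to\sigma(E),\qquad \frac{L}{M^{d-1}}\sum_jT_j(1-T_j)\to\frac{\sigma(E)}3 .
\]
\end{theorem}

Let $m_{\rm sc}$ be the Stieltjes transform of the semicircle law on $[-2,2]$.

\begin{theorem}[Delocalized regime]\label{thm2}
Fix $d\ge3$ and $\lambda,\delta,E_0>0$. In Assumption \ref{ass}, let the $W_a$ be GOE matrices with off-diagonal variance $1/N$, and let $\|A\|\le N^{-\delta}$ and $\|A\|_{\HS}\ge N^\delta$. There is $N_0$ such that, for every fixed $N\ge N_0$ and $|E|\le E_0$,
\begin{equation}\label{golden}
\sigma(E)=(4+\mathrm o_N(1))\,\big(\im m_{\rm sc}(E+\ii\lambda)\big)^2\,\|A\|_{\HS}^2>0 ,
\end{equation}
and for every continuous function $\varphi$ on $[0,1]$,
\begin{equation}\label{dorokhov}
\frac{L}{M^{d-1}}\sum_jT_j\,\varphi(T_j)\to\sigma(E)\int_0^1\varphi(T)\frac{\dd T}{2\sqrt{1-T}}\qquad\text{in probability.}
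\end{equation}
\end{theorem}

\subsection{Preliminaries}
Let $\X$ be a finite set of sites. A \emph{state} is obtained from $H|_\X$ by replacing $V_x$ with $-\ii\lambda$ on a set $\cT$. Sites of $\cT$ are called \emph{open}, or \emph{terminals}. Let $G$ be the Green's function of the state at energy $E$; it exists almost surely. By Ward's identity the matrix
\[
S=1+2\ii\lambda\,G|_{\cT\times\cT}
\]
is unitary, and it is symmetric because $H$ is real. Put $\sT_{ab}=|S_{ab}|^2$ and $\tau_a=1-\sT_{aa}$. The Dirichlet form of the state is
\[
\cE(v)=\langle v,(1-\sT)v\rangle=\tfrac12\sum_{a,b}\sT_{ab}|v_a-v_b|^2=\tfrac12\|[S,v]\|_{\HS}^2 .
\]

To \emph{close} a set $\cC\subset\cT$ is to restore the values of $V$ on $\cC$. The phases $\omega_x=(V_x-\ii\lambda)/(V_x+\ii\lambda)$ are uniform on the unit circle. With $\Omega=\diag(\omega_x)_{x\in\cC}$, the resolvent identity gives
\begin{equation}\label{close}
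G'=G+2\ii\lambda\,G_{\cdot\cC}(\Omega-S_{\cC\cC})^{-1}G_{\cC\cdot},\qquad
S'=S+S_{\cdot\cC}(\Omega-S_{\cC\cC})^{-1}S_{\cC\cdot}\ \text{ on }\cT\setminus\cC .
\end{equation}
A prime always refers to the state after closing. When one terminal $w$ is closed, we write $\tau=\tau_w$ and $\zeta=(\omega_w-S_{ww})^{-1}$. If $\tau>0$, then
\[
\E\zeta=\E\zeta^2=0,\qquad \E|\zeta|^2=1/\tau,\qquad|\zeta|\le2/\tau .
\]
An \emph{adapted procedure} starts with all sites open and closes them one at a time. Each choice may depend on the $W_a$, on independent auxiliary variables, and on the values of $V$ already revealed.

\begin{lemma}\label{wegner}
For the state produced by an adapted procedure, and for its restriction to any fixed subset of $\X$, one has $\E|G_{xy}|^{1/2}\le C\lambda^{-1/2}$.
\end{lemma}
\begin{proof}
Replace $E$ by $E+\ii\eta$, and let $f$ be a unit vector. The function $(-\ii\langle f,Gf\rangle)^{1/2}$ is bounded and holomorphic in each potential in the lower half-plane, so it is a martingale along the procedure. Its modulus is at most $\sqrt2$ times its real part, and initially it is at most $\lambda^{-1/2}$. Now polarize and let $\eta\downarrow0$.
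\end{proof}

We also use the Combes--Thomas estimate \cite{AW}: if all sites of a region are open, the Green's function of that region decays exponentially in the distance.

\subsection{Proof ideas}
A terminal acts as a voltage probe in the sense of B\"uttiker \cite{But}. On average, closing it has the same effect on $\cE$ as eliminating a vertex of an electrical network. We show that a similar comparison holds, as an exact inequality, for a nonlinear function $\cS(v)$ that generates all moments of the $T_j$. This function is the action of Nazarov's circuit theory \cite{Naz}. It is a supermartingale for real voltages and a submartingale for imaginary ones. The two resulting bounds agree at second order, and this forces the fourth-order coefficient, which is the shot noise.

For the full law we must show that the supermartingale loses almost nothing. This is the case if the wave leaving any terminal is spread over many others. We propagate this property to all scales by closing most terminals at each step. The architecture of this part is close to that of \cite{OAI}. There too the potential is revealed while an artificial damping is removed, the Laplacian given by Ward's identity is followed through Schur complements, and a defect is cleared by exposing sites chosen through a regularized projection. We use no result of \cite{OAI}. The Cauchy law removes the need for a self-consistent equation; see \cite{Sab} for another use of its exact structure. The comparison of Dirichlet forms by a matrix martingale follows Kyng and Sachdeva \cite{KS}.

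\section{All energies: Ohm's law and shot noise}\label{sec:all}

\subsection{An exact supermartingale}
Let $v$ be a function on $\cT$ that is either real, or purely imaginary with $|v|\le1/2$. Define
\[
Y=e^{v/2}Se^{-v/2},\qquad Z=\tfrac12(Y+Y^\top),\qquad D=\tfrac12(Y-Y^\top),\qquad\cS(v)=\log|\det Z| .
\]
The matrix $U=Y(Y^\top)^{-1}=e^{v/2}Se^{-v}S^*e^{v/2}$ is positive definite in the first case and unitary in the second. It has determinant $1$, and $-1$ is not an eigenvalue. Denote its eigenvalues by $e^{2s_j}$. Then
\[
\cS(v)=\sum_j\log|\cosh s_j|,\qquad\sum_j(\cosh2s_j-1)=\sum_{a,b}\sT_{ab}\big(\cosh(v_a-v_b)-1\big).
\]
Hence, if $\|Y-S\|\le\epsilon$ with $\epsilon$ small,
\begin{equation}\label{flat}
\cS(v)=\big(\tfrac14+\mathrm O(\epsilon)\big)\sum_{a,b}\sT_{ab}\big(\cosh(v_a-v_b)-1\big).
\end{equation}
If the terminals form two groups on which $v=0$ and $v=\theta$, the cosine-sine decomposition of $S$ gives
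\begin{equation}\label{twoterm}
\cS(v)=\sum_j\log\big(1+T_j\sinh^2(\theta/2)\big),
\end{equation}
where the $T_j$ are the transmission eigenvalues between the groups.

Put $\sR=Z^{-1}$ and $\sJ=D\sR=(U-1)(U+1)^{-1}$. Then $\sR D=-\sJ^\top$. In both cases $\{Y^{-1},(Y^\top)^{-1}\}=\{\bar Y,\bar Y^\top\}$, and therefore
\begin{equation}\label{harm}
Z-D\sR D=2\big(Y^{-1}+(Y^\top)^{-1}\big)^{-1}=\bar\sR .
\end{equation}
For real $v$, the matrix $\sJ$ is Hermitian, $\sR^*\sR=1-\sJ^2$, and $\sR\sJ$ is antisymmetric. It follows that
\begin{equation}\label{bG}
\bG=\begin{pmatrix}\sR&\sJ^\top\\ \sJ&\bar\sR\end{pmatrix}
\end{equation}
is unitary. For imaginary $v$, the matrix $\sJ$ is anti-Hermitian.

\begin{proposition}\label{mart}
Close one terminal $w$, and put $\omega=\omega_w$, $r=\sR_{ww}$, $j=\sJ_{ww}$. Then
\begin{equation}\label{incr}
\cS'(v)=\cS(v)+\log\frac{|\bar\omega-r|^2-j^2}{|\omega-S_{ww}|^2}.
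\end{equation}
Consequently $\E\cS'(v)\le\cS(v)$ for real $v$, and $\E\cS'(v)\ge\cS(v)$ for imaginary $v$.
\end{proposition}
\begin{proof}
Formula \eqref{close} commutes with diagonal conjugation and with transposition. The matrix $\mathbf Z=\left(\begin{smallmatrix}Z&D\\D&Z\end{smallmatrix}\right)$ is a fixed rotation of $Y\oplus Y^\top$. So $\mathbf Z'$ is obtained by subtracting $\omega$ from the diagonal entries of $\mathbf Z$ at the two copies of $w$ and taking the Schur complement of these two indices. Since $D_{ww}=0$,
\[
(S_{ww}-\omega)^2\det Z'=\det\begin{pmatrix}Z-\omega\delta_w\delta_w^\top&D_{\cdot w}\\D_{w\cdot}&Z_{ww}-\omega\end{pmatrix}
=\big[(1-\omega r)(\bar r-\omega)+\omega j^2\big]\det Z ,
\]
where we used \eqref{harm}. The bracket equals $-\omega(|\bar\omega-r|^2-j^2)$.

For real $v$, the number $j$ is real, and $|r|+|j|\le1$ because \eqref{bG} is unitary. So the numerator in \eqref{incr} lies in $[0,|\bar\omega-r|^2]$. For imaginary $v$ we have $j^2\le0$, so it is at least $|\bar\omega-r|^2$. In both cases \eqref{incr} follows, and the inequalities follow from $\E\log|\omega-z|=\max(0,\log|z|)$.
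\end{proof}

Letting a real $v$ tend to zero, we see that $\cE(v)$ is a supermartingale too.

\subsection{Proof of Theorem \ref{thm1}}
Let $g_{L,M}=M^{1-d}\E\sum_jT_j$, and let $F_{L,M}(\theta)$ be $M^{1-d}$ times the expectation of \eqref{twoterm}. A rank $r$ change of the operator changes $\mathsf t$ by rank at most $r$. By interlacing, it changes $\sum_j\varphi(T_j)$ by $\mathrm O(r)$ for smooth $\varphi$ with $\varphi(0)=0$. This has two consequences. First, cutting a large cross-section into cubes of side $M$ shows that $g_{L,M}$ and $F_{L,M}$ have limits $g_L$ and $F_L$ as $M\to\infty$, with errors $\mathrm O(L/M)$. Second, by the Efron--Stein inequality,
\begin{equation}\label{conc}
\Var\Big(LM^{1-d}\sum_j\varphi(T_j)\Big)\le CL^3M^{1-d}.
\end{equation}
So it suffices to study expectations.

\begin{lemma}\label{electrode}
Consider a cylinder or a ring in which closed slabs of width $L$ alternate with open layers, called electrodes. Suppose each electrode contains disjoint leads for the slabs it touches, and $L$ is large. The block of $S$ between adjacent electrodes is then within $e^{-ch_L}$ in norm of the direct sum of the transmission matrices of the slabs between them. The block between electrodes separated by $l\ge1$ others has norm at most $e^{-clh_L}$. Each block has rank at most $2NM^{d-1}$.
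\end{lemma}
\begin{proof}
In any state, the restriction of $G$ to open sites has norm at most $1/\lambda$. Apply the resolvent identity and the Combes--Thomas estimate to the part of an electrode at depth more than $h_L/4$. They show that the block of $G$ between sites at depth at least $h_L/2$ and open sites outside this part has norm at most $e^{-ch_L}$. Now cut the hopping at the outer ends of the leads and use the resolvent identity again. Each cut that is crossed costs a factor $e^{-ch_L}$. The rank bound follows by cutting across the slabs.
\end{proof}

Fix $L_0$ and let $L\to\infty$. Open additional layers in the sample of width $L$, so that it consists of $m=(1+\mathrm o(1))L/(L_0+2h_{L_0}+2)$ slabs of width $L_0$ separated by electrodes. Let $v=l\theta/m$ on the $l$-th electrode. Lemma \ref{electrode} gives $\|Y-S\|=\mathrm O(1/m)$. Then \eqref{flat} gives
\[
M^{1-d}\,|\E\cS(v)|\le\frac{|\theta|^2}{4m}\big(g_{L_0}+e^{-ch_{L_0}}+\mathrm o(1)\big).
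\]
Close the additional sites and apply Proposition \ref{mart}. Since $F_L\ge0$ for real $\theta$ and $F_L\le0$ for imaginary $\theta$, we obtain in both cases that $\limsup_LL|F_L(\theta)|$ is finite and
\begin{equation}\label{upper}
\limsup_{L\to\infty}L|F_L(\theta)|\le\frac{|\theta|^2}4\liminf_{L_0\to\infty}L_0\,g_{L_0}.
\end{equation}
For small real $\theta$ we have $F_L(\theta)\ge(\theta^2/4-C\theta^4)g_L$. Hence $Lg_L$ converges to a finite limit $\sigma$.

Let $\mathfrak m$ be a weak limit point of the measures $LM^{1-d}\E\sum_jT_j\delta_{T_j}$. It has mass $\sigma$. Put $s=\sinh^2(\theta/2)$, so that $\theta^2/4=s-s^2/3+\mathrm O(s^3)$. For small $s$, \eqref{upper} says that
\[
\sigma s-\frac{s^2}2\int T\,\dd\mathfrak m+\mathrm O(s^3)
\]
is at most $\sigma(s-s^2/3)$ when $s>0$, and at least $\sigma(s-s^2/3)$ when $s<0$. Therefore $\int T\,\dd\mathfrak m=2\sigma/3$. With \eqref{conc}, this proves Theorem \ref{thm1}.\qed

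\section{Delocalized phase: closing many terminals}\label{sec:close}

Fix a set $\cU\subset\cT$ of \emph{active} terminals. The others are never closed and serve as the ground. Let
\[
\Gamma=\big((1-\sT)|_{\cU}\big)^{-1},\qquad\|f\|_\Gamma^2=\langle f,\Gamma f\rangle .
\]
Then $\Gamma\ge1/2$ as a form, and $\Gamma$ has nonnegative entries. Minimizing $\cE$ over some active coordinates amounts to restricting $\Gamma$ to the others. Put $\mu_a(y)=\sT_{ay}/\tau_a$ for $y\ne a$, and $\sP_{ay}=\mu_a(y)$. From $\Gamma=\tau^{-1}+\sP\Gamma$ we get
\begin{equation}\label{Gam}
\Gamma_{aa}=\tau_a^{-1}+\|\mu_a\|_\Gamma^2,\qquad
\Gamma_{ab}=(\Gamma\mu_a)(b)=\frac{\sT_{ab}}{\tau_a\tau_b}+\langle\mu_a,\Gamma\mu_b\rangle\quad(a\ne b).
\end{equation}
For $p\ge0$ and $v$ supported in $\cU$, the row sum bound for $\Gamma\diag(p)$ gives
\begin{equation}\label{schur}
\sum_ap_av_a^2\le\|\Gamma p\|_\infty\,\cE(v).
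\end{equation}

We call $\cU$ \emph{$\gamma$-spread} if $\Gamma_{ab}\le\gamma$ for all $a\ne b$. Then $\sT_{ab}\le\gamma$ and $\|\mu_a\|_\Gamma^2\le\gamma$. Throughout this section $\tau_a\ge\tau_*$ on $\cU$ for a constant $\tau_*>0$, and $\gamma$ is small depending on $\tau_*$.

\begin{lemma}\label{onestep}
Close one terminal $w$. Then $\cE'(v)=\min_{v_w}\cE(v)-\sq(v,v)$ for a real symmetric form $\sq$ with
\[
\E\sq=0,\qquad|\sq(u,v)|\le4\,(\Var_{\mu_w}u)^{1/2}(\Var_{\mu_w}v)^{1/2}.
\]
Moreover $\sum_{w\in\cU}\Var_{\mu_w}v\le C\cE(v)$. If $\cU$ is $\gamma$-spread and $v$ is supported in $\cU$, then $\mu_w(v^2)\le\gamma\min_{v_w}\cE(v)$.
\end{lemma}
\begin{proof}
Let $\psi=\psi_w$ be the restriction of $\tau^{-1/2}S_{\cdot w}$ to $\cT\setminus\{w\}$, so that $|\psi|^2=\mu_w$. Let $S_\perp$ be the restriction of $S$ plus $\bar S_{ww}\psi\psi^\top$. Unitarity gives $S_\perp\bar\psi=0$, and $S'=S_\perp+(\tau\zeta-\bar S_{ww})\psi\psi^\top$ with $|\tau\zeta-\bar S_{ww}|=1$. Hence
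\[
\sT'_{xy}=\sT_{xy}+\tau\mu_w(x)\mu_w(y)+2\re\big(\tau\zeta\,\bar S_{\perp,xy}\psi_x\psi_y\big).
\]
The first two terms form the Schur complement, and the last one defines $\sq$. Since $\bar S_\perp\psi=0$, constants can be subtracted from $u$ and $v$. Since $\|S_\perp\|\le1$, the bound on $\sq$ follows. The last two claims follow from $\tau_w\Var_{\mu_w}v\le\sum_y\sT_{wy}(v_y-v_w)^2$ and from \eqref{Gam}, \eqref{schur}.
\end{proof}

A \emph{wave} is a vector $\phi$ on the terminals that changes by $\phi'=\phi+\zeta\phi_wS_{\cdot w}$ when $w$ is closed. The columns of $S$ and of $G$ are waves.

\begin{lemma}[Stability]\label{stab}
Let $\cU$ be $\gamma$-spread with $\log|\cU|\le\gamma^{-0.01}$. Fix $\cU'\subset\cU$ and close $\cC=\cU\setminus\cU'$. Each of the following holds with probability at least $1-\exp(-\gamma^{-0.02})$.
\begin{enumerate}[\rm(i)]
\item On $\cU'$ we have $(1-\gamma^{1/3})\Gamma\le\Gamma'\le(1+\gamma^{1/3})\Gamma$ as forms and $|\tau'_a-\tau_a|\le\gamma^{1/3}$. The set $\cU'$ is $\gamma^{0.9}$-spread.
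\item If $\Gamma_{ab}\le\gamma^2$ for all $a\ne b$ in $\cU'$, then $\cU'$ is $\gamma^{4/3}$-spread.
\item A given wave with $\|\phi\|\le1$ and $\max_\cU|\phi|^2\le\gamma$ satisfies $\max_{\cU'}|\phi'|^2\le\gamma^{0.9}$ and $|\|\phi'\|^2-\|\phi\|^2|\le\gamma^{1/3}$.
\item All entries of $(\Omega-S_{\cC\cC})^{-1}$ are bounded by $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Close $\cC$ in a uniformly random order. When $l$ terminals remain to be closed, the next one, $w$, is uniform among them, and $\sum_l1/l\le2\gamma^{-0.01}$. Suppose the possible increments of a scalar process satisfy $\sum_w\sup_\omega|\Delta_w|^2\le\mathsf v$ at every step. By Freedman's inequality its martingale part then stays below $\gamma^{-0.025}\sqrt{\mathsf v}$, except with probability $2\exp(-c\gamma^{-0.025})$. This allows union bounds over $|\cU|^C$ events.

Put $\bg=\gamma^{0.95}$ and $\pi_a=1/\tau_a(0)$, where $(0)$ marks initial values. We follow the waves $\phi_a=S\delta_a-S_{aa}(0)\delta_a$ and $\phi_a+\ii^l\phi_b$ as long as $a,b$ are open, and also the wave in (iii). We stop when one of them violates
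\[
\|\phi\|\le10,\qquad\max_\cU|\phi|^2\le\bg,\qquad\big\||\phi|^2\big\|_\Gamma^2\le\bg ,
\]
or when $\Gamma\le2\Gamma(0)$ fails on $\cU'$. Before stopping, $|\tau_a^{-1}-\pi_a|\le C\bg^{1/2}$, and the network is $C\bg$-spread by \eqref{Gam}. By Lemma \ref{onestep}, one step changes $\Gamma$ by a factor $1+\mathrm O(\bg)$ as a form.

\smallskip\noindent\emph{Step 1: the forms.} One step changes $\Gamma$ by $\Gamma\sq\Gamma+\Gamma\sq\Gamma'\sq\Gamma$. Restrict this to $\cU'$ and conjugate by $(\Gamma(0)|_{\cU'})^{-1/2}$, and call the result $\Delta_w$. Let $\Theta_w$ be obtained in the same way from $\Gamma\,\Var_{\mu_w}\Gamma$, with the variance viewed as a quadratic form. Lemma \ref{onestep} gives
\[
0\le\Theta_w\le C\bg,\qquad\textstyle\sum_w\Theta_w\le C,\qquad\pm\Delta_w\le5\Theta_w,\qquad0\le\E\Delta_w\le C\bg\,\Theta_w .
\]
Hence $\Delta_w^2\le C\bg\,\Theta_w$. The matrix Freedman inequality \cite{Tro} bounds the tail of a Hermitian martingale of size $n$, with increments at most $J$ and predictable variation at most $\mathsf v$, by $2n\exp(-t^2/(2\mathsf v+2Jt/3))$. It yields the comparison of forms in (i), up to and including the stopping step.

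\smallskip\noindent\emph{Step 2: an almost conserved quantity.} For a wave $\phi$, put $\nu=|\phi|^2$ and $\|f\|_\pi^2=\sum_\cU\pi_yf_y^2$. Define
\[
\cI(\phi)=2\|\nu\|_\Gamma^2-\|\nu\|_\pi^2,\qquad Q(\phi)=\sum_{w\text{ closed}}\pi_w\nu_w^2 ,
\]
where $\nu_w$ is evaluated just before $w$ is closed. We claim that
\begin{equation}\label{conserved}
\cI(\phi)+Q(\phi)=\cI(\phi)(0)+\mathrm O(\gamma^{1.4}).
\end{equation}
Closing $w$ gives $\nu'=\hat\nu+\xi+\xi_1$ off $w$, where
\[
\hat\nu=\nu+\nu_w\mu_w,\qquad\xi=2\re\big(\zeta\sqrt\tau\,\phi_w\bar\phi\psi_w\big),\qquad\xi_1=(\tau|\zeta|^2-1)\nu_w\mu_w .
\]
Both $\xi$ and $\xi_1$ are centered, and $\E\|\xi\|_\pi^2=2\nu_w\langle\pi\nu,\mu_w\rangle$. Let $u=\Gamma\nu$ and $\tilde\xi=\xi+\xi_1$. Off $w$ we have $\Gamma\hat\nu=u$ and $\|\hat\nu\|^2_\Gamma=\|\nu\|^2_\Gamma-\nu_w^2/\tau$. Expanding the squares, the increment of $\cI+Q$ is exactly $\Delta^{(1)}_w+\Delta^{(2)}_w$, with
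\begin{align*}
\Delta^{(1)}_w&=2\sq(u,u)+\langle4u-2\pi\hat\nu,\tilde\xi\rangle+\|\xi\|_\pi^2-\E\|\xi\|_\pi^2,\\
\Delta^{(2)}_w&=2\|\tilde\xi+\sq u\|_{\Gamma'}^2-\|\tilde\xi\|_\pi^2-\|\xi\|_\pi^2+2\nu_w^2(\pi_w-\tau^{-1})-\nu_w^2\|\mu_w\|_\pi^2 .
\end{align*}
The first term is centered. We have $0\le u\le C\bg$ and $\cE(u)\le\bg$. So Lemma \ref{onestep} gives, uniformly in the phases,
\begin{equation}\label{list}
\|\xi\|_\Gamma^2\le C\bg\,\nu_w,\qquad\textstyle\sum_w\big(\|\xi_1\|_\Gamma^2+\|\sq u\|_\Gamma^2\big)\le C\bg^2,\qquad\sum_w\sq(u,u)^2\le C\bg^3 .
\end{equation}
Since $\sqrt{\tau_w}\psi_w=S\delta_w-S_{ww}\delta_w$, we have $\sum_w\psi_w\psi_w^*\le C$. Hence for every real matrix $K\ge0$,
\begin{equation}\label{bessel}
\textstyle\sum_w\langle\xi,K\xi\rangle\le C\bg\sum_y\nu_yK_{yy}.
\end{equation}
Take $K=ff^\top$ with $f=4u-2\pi\nu$, and use \eqref{list} for the other terms. This gives $\sum_w|\Delta^{(1)}_w|^2\le C\bg^3$. Next take $K=\sP\Gamma\sP^\top$, whose diagonal entries are $\|\mu_y\|_\Gamma^2\le C\bg$. This gives $\sum_w\|\sP^\top\xi\|_\Gamma^2\le C\bg^2$. As $\Gamma=\tau^{-1}+\sP\Gamma$, we obtain
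\[
\textstyle\sum_w\big|\|\xi\|_\Gamma^2-\|\xi\|_\pi^2\big|\le C\bg^{3/2}.
\]
With \eqref{list}, this shows $\sum_w|\Delta^{(2)}_w|\le C\bg^{3/2}$. Freedman's inequality now proves \eqref{conserved}.

\smallskip\noindent\emph{Step 3: proof of {\rm(i), (iii)} and {\rm(iv)}.} Initially $\cI\le C\gamma$, and at all times $\cI\ge\frac12\|\nu\|_\Gamma^2$. So \eqref{conserved} gives $\|\nu\|_\Gamma^2+Q\le C\gamma$. The entry $\phi(b)$ is a martingale with increments $\zeta\phi_wS_{wb}$. Their squared bounds add up to at most $C(Q(\phi)Q(\phi_b))^{1/2}\le C\gamma$. By Azuma's inequality, $|\phi(b)|^2\le C\gamma^{0.97}$.

Finally, $\|\phi\|^2$ is a martingale with increments $\sum_{y\in\cT}\tilde\xi(y)$. Their squares, summed over $w$, are at most $C\bg$, by \eqref{bessel} applied on all of $\cT$. Thus the process is not stopped, and (i) and (iii) follow.

For (iv), the $\{x,y\}$ block of $(\Omega-S_{\cC\cC})^{-1}$ is the inverse of the $\{x,y\}$ block of $\Omega-S''$. Here $S''$ is the scattering matrix after closing $\cC\setminus\{x,y\}$. Apply (i) to this set.

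\smallskip\noindent\emph{Step 4: proof of {\rm(ii)}.} Average \eqref{conserved} over the four waves $\phi_a+\ii^l\phi_b$, and subtract the identities for $\phi_a$ and $\phi_b$. With $\nu_a=|\phi_a|^2$, $\nu_b=|\phi_b|^2$ and $f=\bar\phi_a\phi_b$, we find that
\[
\langle\nu_a,\Gamma\nu_b\rangle+\|f\|_\Gamma^2-\langle\nu_a,\pi\nu_b\rangle+Q_{ab},\qquad Q_{ab}=\sum_{w\text{ closed}}\pi_w\nu_a(w)\nu_b(w),
\]
is constant up to $\mathrm O(\gamma^{1.4})$. Initially $\|f\|_\Gamma^2\le\langle\nu_a,\Gamma\nu_b\rangle\le\Gamma_{ab}\le\gamma^2$, by the Cauchy--Schwarz inequality and \eqref{Gam}. At all times the first three terms add up to at least $-C\bg^{3/2}$. So $Q_{ab}\le C\gamma^{1.4}$, and Azuma's inequality gives $\sT'_{ab}\le C\gamma^{1.37}$. By Step 1, $\|\mu'_a\|^2_{\Gamma'}\le2\|\mu_a'\|^2_{\Gamma(0)}\le C\gamma^{1.37}$. Now (ii) follows from \eqref{Gam}.
\end{proof}

We say that a state on a torus $\X$ has \emph{range $(\rho,\sh)$} if $N\le\rho\le|\X|$, and
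\[
|\X|\le e^{\sh/1000},\qquad\max|G_{xy}|\le e^{\sh/1000},\qquad|G_{xy}|\le e^{-\sh}\ \text{ for }|x-y|>\rho .
\]
To thin the terminals at a scale $s$, mark each site independently with probability $p=1/|B(0,s)|$. Let $\mathcal M(s)$ be the set of marked sites that have no other mark within distance $s$.

\begin{lemma}[Range]\label{range}
Let the state have range $(\rho,\sh)$, and let $\cU$ be $\gamma$-spread, with $\gamma\ge1/\rho$ and $\sh\le\gamma^{-0.01}$. Let $s\ge\rho$, and close $\cC=\cU\setminus\mathcal M(s)$. With probability at least $1-e^{-\sh/10}$, we have $|G'_{xy}|\le e^{-\sh/10}$ for all $|x-y|>s^C$.
\end{lemma}
\begin{proof}
Fix $x\in\cU$, and keep the set $\cV=(\cU\cap\mathcal M(s))\cup\{x\}$ open. Let $\alpha,\beta\in\C^\cU$ solve
\[
\beta=S_{\cU\cU}\alpha,\qquad\alpha=\delta_x\ \text{ on }\cV,\qquad\beta=\Omega\alpha\ \text{ off }\cV .
\]
On $\cV$, the vector $\beta$ is the column $x$ of the resulting scattering matrix $S^\cV$.

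For $y\in\cU$, mark $y$ and erase the other marks within distance $s$ of it. Let $\cV_y$ be the resulting open set. Its law is that of $\cV$ conditioned on an event of probability at least $p/e$. The set $\cV_y\setminus\cV$ has at most $C$ points, all in $B(y,2s)$. Let $\mathcal G$ be the event that Lemma \ref{stab}(i) holds for $\cV$ and for all the sets $\cV\cup\cV_y$. On $\mathcal G$, for $y\notin\cV$, closing $\cV_y\setminus\cV$ last gives
\[
|\alpha_y|^2\le C\sum_{y'\in\cV_y\setminus\cV}\big|S^{\cV\cup\cV_y}_{y'x}\big|^2 .
\]
The entries of $S$ are martingales, so their mean squares increase when $\cV\setminus\cV_y$ is closed. Therefore
\begin{equation}\label{switch}
\E\,\mathbf 1_{\mathcal G}\mathbf 1_{y\notin\cV}|\alpha_y|^2\le Cp^{-1}\,\E\sum_{y'\in\cV\cap B(y,2s)}|\beta_{y'}|^2 .
\end{equation}

Let $\chi(y)=\exp\min(|y-x|/\ell,\sh/2)$ with $\ell=s^C$. If $C$ is large, then $\|\chi S\chi^{-1}-S\|\le p^3$. Since $|\alpha|=|\beta|$ off $\cV$,
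\[
\|\chi\beta\|^2_{\ell^2(\cV)}\le1+3p^3\|\chi\alpha\|^2 .
\]
The left side never exceeds $e^\sh$, and $\mathbb P(\mathcal G^c)\le e^{-2\sh}$. Inserting \eqref{switch} and absorbing, we get $\E\|\chi\beta\|^2_{\ell^2(\cV)}\le C$. Using \eqref{switch} again, with probability $1-e^{-\sh/3}$ we have $|\alpha_y|\le e^{-\sh/4}$ whenever $|y-x|\ge\ell\sh$.

For $x\in\cC$, the column $x$ of $(\Omega-S_{\cC\cC})^{-1}$ is $\alpha/(\omega_x-\beta_x)$. The claim follows from \eqref{close} and Lemma \ref{stab}(iv).
\end{proof}

The next lemma shows that an arbitrary defect becomes harmless once its neighborhood has been closed.

\begin{lemma}[Defects]\label{heal}
Let the state have range $(\rho,\sh)$, and let $\cU$ be $\gamma$-spread with $\gamma\ge1/\rho$. Put $\kappa=\gamma^{0.001}$, and assume $\sh\le\kappa^{-0.01}$. Let $F$ be a set of $r\le\kappa^{-0.01}$ sites. Let $\cZ$ contain the $\kappa^{-2}\rho$-neighborhood of $F$, and suppose all terminals in $\cZ$ are active. Close them. With probability at least $1-\exp(-\kappa^{-0.01})$, the following holds.

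Add any real symmetric $\sD$ supported on $F\times F$, such that $\|\sD\|$ and all entries of the new Green's function $G^\sD$ are at most $e^{\sh/1000}$. Then $\cU\setminus\cZ$ is $\kappa^{1/4}$-spread. On this set, $\Gamma$ is within a factor $1\pm\kappa^{1/4}$ of its initial value as a form, and each $\tau_a$ has changed by at most $\kappa^{1/4}$.
\end{lemma}
\begin{proof}
Let $\Psi=\sqrt\lambda\,G_{\cT F}$, whose columns are waves, and let $\epsilon=e^{-\sh/2}$. Let $P$ be the orthogonal projection onto the $r$-dimensional space
\[
\mathcal Y=\{(\Psi y,\epsilon y):y\in\C^F\}\subset\C^\cT\oplus\C^F .
\]
Closed coordinates are set to zero.

\smallskip\noindent\emph{Step 1: closing heavy terminals.} As long as some active $w$ has $P_{ww}>\kappa$, close it. Let $\cC$ be the set closed so far. While $|\cC|\le\kappa^{-2}$, we have $\|(\Omega-S_{\cC\cC})^{-1}\|\le C$. By \eqref{close} and the bound $P_{ww}\le\|\Psi_{w\cdot}\|^2/\epsilon^2$, each chosen terminal lies within $\rho$ of $F\cup\cC$, hence in $\cZ$. We claim that the process ends within $\kappa^{-2}$ steps, except with probability $\exp(-c\kappa^{-2})$.

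Let $w_l$ be the $l$-th chosen terminal, and $\psi_l$ its vector from Lemma \ref{onestep} at that time. By \eqref{close}, $\psi_l$ differs from its initial value by at most $C\kappa^{-1}\sqrt\gamma$. So the Gram matrix of $\delta_{w_1},\psi_1,\delta_{w_2},\psi_2,\dots$ is within $\gamma^{0.4}$ of the identity. Let $e_1,f_1,e_2,f_2,\dots$ be their Gram--Schmidt orthonormalization. Up to conjugation by a unitary within $C\gamma^{0.4}$ of the identity, step $l$ acts on $\mathcal Y$ by the map $\mathcal W_l$ that fixes $e_l^\perp$ and sends $e_l$ to $\zeta\sqrt\tau f_l$. For a small constant $c_0$, define
\[
\|\phi\|_l^2=\|\phi\|^2-(1-c_0)\sum_{i\le l}|\langle f_i,\phi\rangle|^2,\qquad
\eta_{i,l}=\max_{\phi\in\mathcal Y_l}\frac{|\langle f_i,\phi\rangle|^2}{\|\phi\|_l^2},
\]
where $\mathcal Y_l$ is the space after $l$ steps. Then $\sum_{i\le l}\eta_{i,l}\le r/c_0$.

We have $\|\mathcal W_l\phi\|_l\le\|\phi\|_{l-1}$, and $\mathcal W_l$ preserves $\langle f_i,\cdot\rangle$ for $i<l$. So $\eta_{i,l}\ge\eta_{i,l-1}-C\gamma^{0.4}$. There is a unit vector in $\mathcal Y_{l-1}$ whose $w_l$-coordinate has modulus at least $\sqrt\kappa$. The new component of this vector along $f_l$ is an affine function of $\zeta$ with slope at least $c\sqrt\kappa$. Hence $\eta_{l,l}\ge c\kappa$ with conditional probability at least $1/2$. This can happen at most $Cr/\kappa$ times, which proves the claim.

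\smallskip\noindent\emph{Step 2: closing the rest of $\cZ$.} A union bound over all sets of at most $\kappa^{-2}$ terminals shows that Lemma \ref{stab}(i) holds after Step 1. Now apply Lemma \ref{stab} with parameter $\kappa$ to the other terminals in $\cZ$. Use part (iii) for an orthonormal basis of $\mathcal Y$ and for the combinations needed to polarize. The basis stays nearly orthonormal, so at the end $P_{aa}\le2r\kappa^{0.9}$ on $\cU\setminus\cZ$.

\smallskip\noindent\emph{Step 3: adding $\sD$.} The scattering matrix changes by $X=2\ii\Psi K\Psi^\top$, where $K=-\sD+\sD G^\sD\sD$. We have $\|X\|\le2$ by unitarity. Also $2\epsilon\|K\|\|\Psi\|\le1$, by \eqref{close} and Lemma \ref{stab}(iv). Hence
\[
\|X_{a\cdot}\|^2\le P_{aa}\big\|2(\Psi^*\Psi+\epsilon^2)^{1/2}K\Psi^\top\big\|^2\le5P_{aa}.
\]
Since $\tr P=r$, \eqref{schur} gives $\|[X,v]\|_{\HS}^2\le Cr\kappa^{0.9}\cE(v)$ for $v$ supported in $\cU\setminus\cZ$. So $\cE$ changes by a factor $1+\mathrm O(\kappa^{0.4})$, and the three conclusions follow.
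\end{proof}

\section{Delocalized phase: multi-scale analysis}\label{sec:msa}

We now work in the setting of Theorem \ref{thm2}, with $N$ large. Choose a large constant $C_0=C_0(d)$, and then a large constant $B=B(d)$. Put $n_0=2\log N$, $n_{k+1}=n_k^B$, and
\[
\rho_k=e^{n_k},\qquad R_k=\lceil\rho_k^{C_0}\rceil,\qquad\gamma_k=\exp(-n_k^{1/B}),\qquad\e_k=\exp(-n_k^{B+1}),\qquad\sigma_{k+1}=(1-\gamma_k^{1/4})\sigma_k .
\]
The constants $\tau_*$ and $\sigma_0$ are fixed in Appendix \ref{app}. We drop the index $k$ when it is clear. Note that $\gamma^{-c}$ exceeds every fixed power of $n$. For a function $v$ on the terminals, $\tilde v$ denotes its extension to all sites by the value at the nearest terminal, with ties broken by a translation invariant rule.

\begin{definition}\label{good}
The block of $x$ is \emph{$k$-good} if the restriction of the state to $B(x,2R)$ has the following properties.
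\begin{enumerate}[\rm(G1)]
\item The norm of the operator and the entries of $G$ are at most $1/\e$. For $y\in B(x,R)$ and $|y-y'|>\rho$, we have $|G_{yy'}|\le\e^{10}$.
\item The terminals in $B(x,R)$ form a $\gamma$-spread set and satisfy $\tau_a\ge(2+2^{-k})\tau_*$.
\item Every ball of radius $\rho$ in $B(x,R)$ contains a terminal. Terminals $a,b\in B(x,R-10\rho)$ with $|a-b|\le3\rho$ are joined in $B(a,10\rho)$ by a path of edges with $\sT\ge1/\rho$.
\item Let $\cE_x$ be the part of $\cE$ coming from edges inside $B(x,R)$, and let $\mathsf Af(x)$ be the average of $f$ over $B(x,R-\sqrt R)$. For all real $v$,
\[
\cE_x(v)\ge\sigma_k\,|B(x,R)|\,\big(\mathsf A\nabla_1\tilde v(x)\big)^2 .
\]
\end{enumerate}
\end{definition}

\begin{proposition}\label{msa}
For every $k$ there is a translation invariant adapted procedure with the following properties, on every torus with sides at least $10R_k$. The state of a block depends only on the random variables within distance $\rho_k$. Each block is $k$-good with probability at least $1-\e_k^{1/4}$.
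\end{proposition}

We first record what goodness gives globally.

\begin{lemma}\label{glue}
Suppose that all blocks of a torus $\X$ are $k$-good and that $|\X|\le\e^{-1/100}$.
\begin{enumerate}[\rm(i)]
\item We have $|G_{xy}|\le4\e^{-1}2^{-|x-y|/(2R+1)}$. The rows of $G$ indexed by $B(x,R)$ agree with those of the restriction to $B(x,2R)$, up to $\e^8$ in each entry.
\item For all $v$, we have $\|\nabla\tilde v\|^2\le\rho^C\cE(v)$ and $(1-\e)\sigma_k\|\nabla_1\mathsf A\tilde v\|^2\le\cE(v)$.
\item Suppose that the $\rho$-neighborhood of $\cU$ covers at most half of the torus, or is contained in disjoint slabs thinner than the transverse sides of the torus. Then $\cU$ is $2\gamma$-spread, and
\begin{equation}\label{sob}
\|v\|_{6}^2\le\rho^C\cE(v)\qquad\text{for $v$ supported in $\cU$.}
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G^B$ be the Green's function of $B=B(x,2R)$. For $y\in B(x,R)$,
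\begin{equation}\label{gri}
G_{yz}=G^B_{yz}-\sum_{u\in B,\,u'\notin B}G^B_{yu}\Lambda_{uu'}G_{u'z}.
\end{equation}
By (G1) the coefficients in this sum add up to at most $R^C\e^{10}$. Iterating gives (i). Summing (G3) and (G4) over the blocks gives (ii). The bound \eqref{sob} follows from (ii) and the Sobolev and Poincar\'e inequalities, since $2d/(d-2)\le6$.

By Nash's argument \cite{CKS}, \eqref{sob} bounds the entries of $\exp(-t(1-\sT)|_\cU)$ by $\rho^Ct^{-3/2}$. The corresponding walk jumps at rate one, and jumps longer than $\rho$ have negligible rate. Splitting the time integral for $\Gamma$ at $t=|a-b|/(10\rho)$, we get
\begin{equation}\label{decay}
\Gamma_{ab}\le\rho^C|a-b|^{-1/2}.
\end{equation}
Stopping the walk when it leaves $B(b,R)$, and using (G2), gives $\Gamma_{ab}\le\gamma+\e+\rho^CR^{-1/2}\le2\gamma$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{msa}]
For $k=0$ we leave all sites open; see Appendix \ref{app}. We now pass from $k$ to $k+1$, and use primes for the parameters at level $k+1$. Put $m=\lceil7\log n\rceil$ and, for $0\le j\le m$,
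\[
\rho_{(0)}=R^2,\quad s_j=\rho_{(j)}^{C_0},\quad\rho_{(j+1)}=s_j^{C_0},\quad\gamma_{(j)}=(2\gamma)^{(4/3)^j},\quad\sh_j=10^{-j}\gamma^{-1/200}.
\]
If $B$ is large, then $\log\rho_{(m)}\le n^{B-1}$. Also $\gamma_{(m)}\le\exp(-n^2)$, and $\sh_m$ exceeds every fixed power of $n$.

Call a block a \emph{defect} if it is not $k$-good, and let $\cZ$ be the $\rho_{(m)}^2$-neighborhood of the defects. The new procedure keeps open exactly those level-$k$ terminals that lie in $\bigcap_{j<m}\mathcal M(s_j)$ and not in $\cZ$, with new independent marks. It is adapted and has the required dependence range.

It suffices to consider the block $0$ on a torus of side $10R'$. We apply the new procedure only in $\mathcal A=B(0,3R')\cup\cZ$, which does not affect the goodness of that block. We call the result the \emph{actual} state. Below we discard events of probability at most $\e'$, and one event of probability at most $\e'^{1/3}$.

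\smallskip\noindent\emph{Step 1: a reference state.} We use the resampling algorithm of Moser and Tardos \cite{MT}. As long as there is a defect, resample all variables within distance $3R$ of it. A prescribed sequence of $J$ resamplings occurs with probability at most $\e^{J/4}$, because the $J$ failures involve disjoint sets of independent samples. Take $J=\lceil n^{B(B+1)}\rceil$. Except with probability $(|\X|\e^{1/4})^J\le\e'$, the algorithm ends within $J$ steps.

In that case the defects are covered by $J$ balls of radius $6R$. Moreover, there is a \emph{reference} state, with all blocks $k$-good, that agrees with the level-$k$ state outside the $10JR$-neighborhood $F$ of the defects. We condition on the level-$k$ state and fix such a reference. Its active terminals are those in $\mathcal A$. They are closed with the true values of $V$ outside $F$, and with independent copies in $F$.

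\smallskip\noindent\emph{Step 2: thinning.} By Lemma \ref{glue}, the reference has range $(\rho_{(0)},\sh_0)$, is $\gamma_{(0)}$-spread, and satisfies \eqref{sob}. For $j=0,\dots,m-1$, close the active terminals outside $\mathcal M(s_j)$.

Suppose that before round $j$ the state has range $(\rho_{(j)},\sh_j)$ and is $\gamma_{(j)}$-spread. By Lemma \ref{stab}(i), \eqref{sob} still holds. So \eqref{decay} holds with $\rho_{(j)}$ in place of $\rho$, and $\Gamma_{ab}\le\gamma_{(j)}^2$ for $|a-b|>s_j$. By Lemma \ref{stab}(ii), the next state is $\gamma_{(j+1)}$-spread. By \eqref{close} and Lemma \ref{stab}(iv), its entries of $G$ are at most $\exp(2^{j+1}n^{B+2})$. By Lemma \ref{range}, it has range $(\rho_{(j+1)},\sh_{j+1})$.

\smallskip\noindent\emph{Step 3: return to the actual state.} We have $|F|\le e^{Cn}$, so Lemma \ref{heal} applies with $\gamma_{(m)}$ and $\sh_m$. After closing $\cZ$, the actual state differs from the reference by a real block diagonal matrix $\sD$ supported on $F$. The required bounds on $\sD$ and $G^\sD$ follow from the tails of the entries and from Lemma \ref{wegner}.

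So the active set of the actual state is $\gamma'/2$-spread. The total change of each $\tau_a$ is at most $\gamma^{0.3}$. Let $\cE'$ be the actual Dirichlet form, and $\cE$ that of the initial reference. Every $f$ supported on the actual active terminals has an extension $u$ to the terminals of the initial reference with
\begin{equation}\label{compare}
\cE(u)\le(1+\gamma^{0.3})\,\cE'(f).
\end{equation}

Put $\rho_*=\rho_{(m)}^C$. A level-$k$ terminal outside $\cZ$ is kept with probability at least $\rho_{(m)}^{-C}$. These events are independent at distances above $2s_{m-1}$, and $\cZ$ is covered by $J$ balls of radius $2\rho_{(m)}^2$. So every ball of radius $\rho_*$ contains a terminal of the actual state.

Next let $|x-y|>\rho_*$. There is a ball around $x$, not containing $y$, whose boundary is at distance more than $\rho_{(m)}$ from $\cZ\cup\{x,y\}$. Let $\chi$ be its indicator. Let $\hat G$ be the Green's function of the reference after Step 2, and let $\hat\sD$ be the difference of the two operators. It is block diagonal and supported in $\cZ$. On the set $\cZ\cup\{x,y\}$, the resolvent identity gives
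\[
[\chi,G]=(1-G\hat\sD)\,[\chi,\hat G]\,(1-\hat\sD G).
\]
Hence $|G_{xy}|\le e^{-\sh_m/2}$.

By Lemma \ref{wegner}, the norm bounds in (G1) hold for the restriction to $B(0,2R')$, except with probability $\e'^{1/3}$. By the resolvent identity, the rows of the two Green's functions indexed by $B(0,R')$ then differ by at most $e^{-\sh_m/4}$. This proves (G1) and (G2). It also lets us check (G3) and (G4), with some room, for the actual state on the torus.

\smallskip\noindent\emph{Step 4: proof of {\rm(G3)}.} Put $\ell=\rho_*^{C}$, with $C$ large. Suppose that terminals $a,b\in B(0,R')$ with $|a-b|\le3\rho_*$ are not joined in $B(a,\ell^2)$ by edges with $\sT\ge\ell^{-2}$. Let $\varpi(y)=\exp(-2|y-a|_1/\ell)$, where $|\cdot|_1$ is the $\ell^1$-distance of the blocks.

Split the terminals of $B(a,\ell^2)$ into the component of $a$ and the rest. Each part defines a set of sites through nearest terminals. Let $K$ be the part whose set $\tilde K$ has the smaller $\varpi$-measure; this measure is at least $1/2$. Put $f=\mathbf 1_K\sqrt\varpi$. By the range bound, $\cE'(f)\le\rho_*^{C'}\ell^{-2}\varpi(\tilde K)$.

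On the other hand, $\varpi$ is a product of one-dimensional exponential weights, so its Cheeger constant is at least $c/\ell$. With \eqref{compare} and Lemma \ref{glue}(ii), this gives $\cE'(f)\ge\rho_*^{-C'}\ell^{-1}\varpi(\tilde K)$. Here $C'$ does not depend on $\ell$, so we have a contradiction. Since $\ell^2\ll\rho'$, concatenating such paths proves (G3).

\smallskip\noindent\emph{Step 5: proof of {\rm(G4)}.} Let $Q=B(0,R')$ and $\epsilon=R'^{-1/8}$. Normalize $v$ so that its energy inside $Q$ is $\epsilon^2|Q|$. Let $0\le\chi\le1$ be equal to $1$ on $B(0,R'-\sqrt{R'})$, vanish outside $B(0,R'-\sqrt{R'}/2)$, and have Lipschitz constant $C/\sqrt{R'}$. Put $f=\chi e^{\ii\tilde v}$. Since
\[
|f_a-f_b|^2\le(\chi_a-\chi_b)^2+\chi_a\chi_b(v_a-v_b)^2,
\]
we have $\cE'(f)\le(\epsilon^2+\rho'^C/R')|Q|$.

Take $u$ from \eqref{compare}, and let $u^\sharp=\mathsf A\tilde u$, where both the extension and the average are those of level $k$. By Lemma \ref{glue}(ii) and Step 4, the quantities $\|u^\sharp-f\|$, $\|\nabla u^\sharp\|$ and $\|\nabla f\|$ are at most $\rho'^C\epsilon|Q|^{1/2}$. The same bound holds for $\nabla\tilde v$ on the support of $\chi$. Summation by parts and $|\sin t-t|\le t^2$ now give, up to errors $\mathrm O(\rho'^C\epsilon^2|Q|)$,
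\[
\sum_{y\in B(0,R'-\sqrt{R'})}\nabla_1\tilde v(y)\approx\sum_y\chi_y\chi_{y+e_1}\sin\nabla_1\tilde v(y)=\im\langle f,\nabla_1f\rangle\approx\im\langle u^\sharp,\nabla_1u^\sharp\rangle .
\]
The last term is at most $\|u^\sharp\|\|\nabla_1u^\sharp\|\le(1+2\gamma^{0.3})\,\epsilon|Q|/\sqrt{\sigma_k}$ in absolute value. If $C_0$ is large, then $\rho'^C\epsilon\le1/\rho'$. This proves (G4) with $\sigma_{k+1}$.
\end{proof}

\section{Delocalized phase: transmission eigenvalues}\label{sec:dor}

\subsection{The loss of the supermartingale}
\begin{lemma}\label{loss}
There is a constant $\theta_0>0$ with the following property. Let $\X$ and $\cU$ be as in Lemma \ref{glue}{\rm(iii)}. Let $v:\cT\to[0,\theta]$ with $\theta\le\theta_0$, and let $v^1$ minimize $\cE$ among functions equal to $v$ off $\cU$. Let $\epsilon\in[\e,\theta_0]$. Suppose that either $\theta\le\epsilon$, or $|v_a-v_b|\le\epsilon\rho^{-d-2}$ whenever $|a-b|\le\rho$. Then, after closing all of $\cU$,
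\[
\E\cS'(v)\ge\big(\tfrac14-C\epsilon-\gamma^{1/2}\big)\cE(v)-C\cE(v-v^1)-\e .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: calculus.} Recall $\bG$ from \eqref{bG}, and let $\Sigma$ exchange its two components. Differentiating $v$ in the direction $f$ gives $\partial_fZ=\frac12[f,D]$ and $\partial_fD=\frac12[f,Z]$. With \eqref{harm} and $\bG\Sigma\bG=\Sigma$, we obtain
\begin{equation}\label{calc}
\partial_f\cS=\tr f\sJ,\qquad\partial_f\bG=\tfrac12(f\Sigma-\bG f\Sigma\bG)=\tfrac12[f,\bG]\Sigma\bG,\qquad\partial_f^2\cS=\tfrac18\|[f,\bG]\|_{\HS}^2 .
\end{equation}
At $v=0$ we have $\bG=\bG^0:=\bar S\oplus S$. Put $\bX=\bG-\bG^0$. Integrating \eqref{calc} along the segment from $0$ to $v$ gives
\[
\|[f,\bG]\|_{\HS}^2\asymp\cE(f),\qquad\|\bX\|\le\theta,\qquad\|\bX\|_{\HS}^2\le C\cE(v),\qquad\cS(v)\asymp\cE(v).
\]
The Hessian of $\cS$ is a graph Laplacian, so $\cS$ is convex and submodular. Hence its minimizer with given values off $\cU$ again takes values in $[0,\theta]$.

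Let $\mathbf j$ be the gradient of $\cS$ in the open active coordinates, so that $\mathbf j_a=\sJ_{aa}$. Let $\Gamma$ denote the \emph{initial} matrix throughout. Write $|\bX_{ab}|$ for the norm of a $2\times2$ block, and define
\[
K=\|\mathbf j\|_\Gamma^2,\qquad I=\sum_{a,b\text{ open and active}}|\bX_{ab}|^4 .
\]
Initially $\|Y-S\|\le C\epsilon$, so $\|\bX\|\le C\epsilon$ and $I\le C\epsilon^2\cE(v)$. Moreover,
\[
\partial_f\cS=\tfrac12\sum_{a,b}\sR_{ba}S_{ab}(f_a-f_b)\sinh\frac{v_a-v_b}2 .
\]
Write $\sR=\bar S+(\sR-\bar S)$ here and use the Cauchy--Schwarz inequality. This shows that initially
\begin{equation}\label{init}
K+I\le C\cE(v-v^1)+C\epsilon^2\cE(v)+\e^2 .
\end{equation}

\smallskip\noindent\emph{Step 2: one closing at fixed $v$.} Close $\cU$ in a uniformly random order. By Lemma \ref{stab}(i) and a union bound over the steps, we may stop the process unless the following bounds hold at all times. The active terminals have $\tau_a\ge\tau_*$ and $\sT_{ab}\le\bg:=(2\gamma)^{0.9}$ for $a\ne b$, and the current form is comparable to the Schur complement of the initial one. Stopping contributes at most $\e^2$ to all expectations below.

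The matrix $\bG$ is the partial inverse of the matrix $\mathbf Z$ in the proof of Proposition \ref{mart}, taken in the first component. Therefore closing $w$ gives
\[
\bG'=\bG+\bG_{\cdot w}\boldsymbol\zeta\,\bG_{w\cdot},\qquad\boldsymbol\zeta=\big(\diag(\bar\omega,\omega)-\bG_{ww}\big)^{-1}.
\]
For small $\theta_0$ we have $\|\bG_{ww}\|\le1-c$. So $\boldsymbol\zeta$ is bounded and $\E\boldsymbol\zeta=\mathrm O(|\mathbf j_w|)$. The expectation of the increment \eqref{incr} is a smooth function of $(r,j)$, even in $j$ and zero at $j=0$. Thus it is $\mathrm O(j^2)$, and its first derivatives are $\mathrm O(|j|)$. Write $\Delta_w$ for the increment caused by closing $w$. Since $\|\mathbf j\|^2\le2K$,
\begin{equation}\label{dS}
\textstyle\sum_w\E\Delta_w\cS\ge-CK .
\end{equation}

The vector $\Delta_w\mathbf j$ is the gradient in $v$ of the increment \eqref{incr}. By \eqref{calc}, $|\langle f,\E\Delta_w\mathbf j\rangle|\le C|\mathbf j_w|\,\|[f,\bG]_{w\cdot}\|$. Taking $f=\Gamma\mathbf j$ gives $\sum_w|\langle\Gamma\mathbf j,\E\Delta_w\mathbf j\rangle|\le CK$. Also $\partial_{v_a}r=-\sR_{wa}\sJ_{aw}$, and the gradient of $j$ is bounded in $\ell^1$. Using $\Gamma_{ab}\le C\delta_{ab}+2\gamma$, we get
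\[
\|\Delta_w\mathbf j\|_\Gamma^2\le C\mathbf j_w^2+C\sum_{a\ne w}|\sR_{wa}|^2|\sJ_{aw}|^2+C\gamma\|\sJ_{\cdot w}\|^2 ,
\]
where $a$ runs over open active terminals. Since $|\sR_{wa}|^2\le2\bg+2|\bX_{wa}|^2$, we conclude that
\begin{equation}\label{dK}
\textstyle\sum_w\E\Delta_wK\le C\big(K+I+\bg\,\cS\big).
\end{equation}

Finally consider $I$. The deletion of the entries with an index $w$ contributes at most $-I$ to $\sum_w\Delta_wI$. For $a,b\ne w$,
\[
|\Delta_w\bX_{ab}|\le C\Big(\sT_{aw}^{1/2}|\bX_{wb}|+|\bX_{aw}|\sT_{wb}^{1/2}+|\bX_{aw}||\bX_{wb}|+|\bX_{ww}|\sT_{aw}^{1/2}\sT_{wb}^{1/2}\Big).
\]
Let $\Xi_{ab}=|\bX_{ab}|^2$ on open active terminals. Then $\|\Xi\|\le C\theta^2$, $\tr\Xi^2=I$, and
\[
\textstyle\sum_w|\Delta_w\bX_{ab}|^2\le C\bg+C(\Xi^2)_{ab}.
\]
Expand $|\bX_{ab}+\Delta_w\bX_{ab}|^4$ and sum over $a,b,w$. The terms of order at least two in $\Delta_w\bX$ contribute at most $C\theta^2I+C\bg\,\cS$. For the linear term, the matrix $\sum_w\E\Delta_w\bX$ has Hilbert--Schmidt norm at most $C\|\mathbf j\|$, because $\bG$ is unitary. So it contributes at most $C\theta\sqrt{IK}$. Altogether,
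\begin{equation}\label{dI}
\textstyle\sum_w\E\Delta_wI\le-(1-C\theta)I+C\theta K+C\bg\,\cS .
\end{equation}

\smallskip\noindent\emph{Step 3: iteration.} Divide the process into at most $1+\log_2|\cU|$ rounds, each closing half of the remaining terminals. At the start of each round, replace $v$ by the minimizer of $\cS$ on the open active terminals. This makes $K=0$ and does not affect the final value of $\cS$.

By strong convexity, the replacement lowers $\cS$ by at most $CK$, and the change of $v$ has energy at most $CK$. By \eqref{calc}, it changes $\bX$ by a matrix of norm at most $2\theta$ and squared Hilbert--Schmidt norm at most $CK$. So it replaces $I$ by at most $1.1I+C\theta^2K$.

Let $I_l$ be the expectation of $I$ at the start of round $l$, after this replacement. By Proposition \ref{mart}, $\E\cS$ never exceeds its initial value $\cS_0$. In one round, the reciprocals of the numbers of remaining terminals add up to a value in $[1/2,1]$. By \eqref{dK}, \eqref{dI} and Gr\"onwall's inequality, $\E K\le C(I_l+\bg\,\cS_0)$ throughout round $l$. For small $\theta_0$ it follows that
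\[
I_{l+1}\le\tfrac34I_l+C\bg\,\cS_0 .
\]
By \eqref{dS}, the total expected decrease of $\cS$ is at most $C(K+I)(0)+C\bg\,\cS_0(1+\log|\cU|)$. Now use \eqref{init} and \eqref{flat}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Let $L$ be large and $M=L^3$. Choose $k$ with $R_k^{10}\le L<R_{k+1}^{10}$. Then $\e$ is smaller than every power of $1/L$. By Proposition \ref{msa}, all blocks of the systems below are good, except on an event whose contribution is negligible.

For terminals with $|a-b|\le\rho$, let $\hat\sT_{ab}$ be the average of the values of $\sT_{ab}$ in the restrictions of the level-$k$ state to $B(a,2R)$ and $B(b,2R)$. Put $\hat\sT_{ab}=0$ otherwise. By Lemma \ref{glue}(i), $\sT=\hat\sT+\mathrm O(\e)$. For $\sqrt L/2\le L'\le L$, let $g^{\rm cl}(L')$ be $M^{1-d}$ times the expected effective conductance between $\{a_1\le0\}$ and $\{a_1\ge L'\}$ in the network $\hat\sT$.

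\smallskip\noindent\emph{Step 1: $g_{L'+8R}\le g^{\rm cl}(L')+\mathrm o(1/L')$.} Take the sample of width $L'+8R$. Run the level-$k$ procedure in the slab, using independent copies for the variables in the leads, and leave the leads open. Blocks at distance more than $2R$ from the leads are good. By \eqref{gri} and Lemma \ref{wegner}, $\sT_{ab}=\hat\sT_{ab}+\mathrm O(\e)$ whenever $a$ or $b$ lies in such a block. Cutting the sample in the middle shows in the same way that $\sT_{ab}=\mathrm O(\e)$ for $a,b$ near opposite leads. Let $v$ be the classical minimizer for the central $L'$ layers, and close the slab. The claim follows because $\cE(v)$ is a supermartingale.

\smallskip\noindent\emph{Step 2: the reverse bound.} Take a ring made of two slabs of width $L'$ and two electrodes of thickness $10R+2h_L+2$. Close the slabs completely. If the electrodes are open, with voltages $0$ and $\theta$, then Lemma \ref{electrode} gives $\E\cS=2M^{d-1}(F_{L'}(\theta)+\mathrm o(1/L'))$. Passing to the level-$k$ state in the electrodes can only decrease $\E\cS$, by Proposition \ref{mart}. The resulting state is the one obtained from the level-$k$ state on the ring by closing the set $\cU$ of terminals in the slabs. So Lemma \ref{loss} gives, for every $v$ satisfying its hypotheses with these boundary values,
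\begin{equation}\label{lower}
2M^{d-1}\big(F_{L'}(\theta)+\mathrm o(1/L')\big)\ge\big(\tfrac14-C\epsilon-\gamma^{1/2}\big)\E\cE(v)-C\,\E\cE(v-v^1).
\end{equation}
Take $v=v^1$ and $\epsilon=\theta$. Let $L\to\infty$, and then $\theta\to0$. Together with Step 1 and Theorem \ref{thm1}, this shows that
\begin{equation}\label{cl}
L'g^{\rm cl}(L')\to\sigma(E)\qquad\text{uniformly for }\sqrt L/2\le L'\le L .
\end{equation}
By Lemma \ref{glue}(ii) and the Cauchy--Schwarz inequality, $L'g^{\rm cl}(L')\ge(1-\mathrm o(1))N\sigma_k$. Hence $\sigma(E)\ge(1-\mathrm o_N(1))N\sigma_0$. With Appendix \ref{app}, this proves \eqref{golden}.

\smallskip\noindent\emph{Step 3: the bimodal law.} Fix $\theta\le\theta_0$ and use \eqref{lower} for the width $L$. Divide each slab into $m=(1+\mathrm o(1))\sqrt L$ layers of width $\lfloor\sqrt L\rfloor$, separated by gaps of width at least $2\rho$. Let $v$ be constant on the gaps, and let it change by $\theta/m$ across each layer according to the classical minimizer. By the maximum principle, $v$ satisfies the hypothesis of Lemma \ref{loss} with $\epsilon=L^{-1/4}$.

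By \eqref{cl}, both $\E\cE(v)$ and $\E\cE(v^1)$ equal $2M^{d-1}\theta^2(\sigma+\mathrm o(1))/L$. Since $\cE(v-v^1)=\cE(v)-\cE(v^1)$, \eqref{lower} gives $\liminf LF_L(\theta)\ge\sigma\theta^2/4$. With \eqref{upper}, every limit point $\mathfrak m$ therefore satisfies, for all small $s>0$,
\[
\int\frac{\log(1+sT)}T\,\mathfrak m(\dd T)=\sigma\,\mathrm{arsinh}^2\sqrt s=\sigma\int_0^1\frac{\log(1+sT)}{T}\frac{\dd T}{2\sqrt{1-T}} .
\]
Comparing Taylor coefficients identifies all moments of $\mathfrak m$. Now \eqref{conc} and polynomial approximation give \eqref{dorokhov}.\qed

\appendix
\section{Auxiliary estimates at the initial scale}\label{app}

Let all sites be open. Put $z=E+\ii\lambda$, $m=m_{\rm sc}(z)$, $\sg_a=(W_a-z)^{-1}$, and $\mathsf c=4(\im m)^2\|A\|_{\HS}^2$. The map $W\mapsto(W-z)^{-1}$ is Lipschitz in the Hilbert--Schmidt norm, and $\E\sg_a=(m+\mathrm O(1/N))I$. So Gaussian concentration gives, with probability $1-e^{-N^c}$,
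\[
\|W_a\|\le3,\qquad\max_{i,j}|(\sg_a)_{ij}-m\delta_{ij}|\le N^{-1/4},\qquad4\lambda^2\|\sg_aA\sg_b\|_{\HS}^2=(1+\mathrm o(1))\mathsf c\quad(a\ne b).
\]
For the last estimate we used Ward's identity to compute the mean. The same identity shows that the off-diagonal part of each row of $\sg_a$ has squared norm $|m|^2\im m/\lambda+\mathrm o(1)$. Its law is rotation invariant. Hence, with the same probability, at least $0.9N$ entries of each row have squared modulus at least $c/N$.

Assume these bounds on $B(x,2R_0)$. The Neumann series in $\Lambda$ gives $\|G-\bigoplus_a\sg_a\|\le C\|A\|$. For blocks at $\ell^1$-distance $l\ge1$ it gives $\|G_{ab}\|_{\HS}\le C\|A\|_{\HS}(C\|A\|)^{l-1}$. For neighboring blocks, $G_{ab}$ equals $-\sg_a\Lambda_{ab}\sg_b$ up to an error $C\|A\|\|A\|_{\HS}$ in this norm. This proves (G1) and has the following consequences.
\begin{itemize}
\item We have $\tau_y=4\lambda|m|^2\im m+\mathrm o(1)\ge4\tau_*$ for a suitable constant $\tau_*$, and $\sT_{yy'}\le N^{-c}$ for $y\ne y'$.
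\item Each site $y$ has $\sT_{yy'}\ge c/N$ for at least $0.8N$ sites $y'$ of its own block.
\item Neighboring blocks are joined by total conductance $(1+\mathrm o(1))\mathsf c$. Each site has total conductance at most $C\|A\|^2$ to other blocks.
\end{itemize}
Since $\rho_0=N^2$, (G3) follows.

Let $\bar v$ be the block average of $v$. Any two sites of a block have at least $0.6N$ common neighbors in the sense of the second item. So the edges inside the blocks have energy at least $c\|v-\bar v\|^2$. By the third item, on any box,
\[
\cE(v)\ge c\|v-\bar v\|^2+(1-\mathrm o(1))\,\mathsf c\sum_{a\sim b}|\bar v_a-\bar v_b|^2 .
\]
This gives (G4) with $\sigma_0=(1-\mathrm o(1))\mathsf c/N$. If $v$ is supported in $B(x,R_0)$, the transience of $\Z^d$ gives $\max|\bar v|^2\le C\cE(v)/\mathsf c$. Hence $\|\mu_y\|_\Gamma^2\le C(\max\mu_y+1/\mathsf c)\le N^{-c}$, and (G2) follows from \eqref{Gam}. This proves Proposition \ref{msa} for $k=0$.

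Finally, start from the sample with all sites open, and let $v$ be linear in the slab and constant in the leads. The bounds above give $\E\cE(v)\le(1+\mathrm o_N(1))\,\mathsf c\,M^{d-1}/L$ for large $L$. Since $\cE(v)$ is a supermartingale, $\sigma(E)\le(1+\mathrm o_N(1))\mathsf c$. This is the upper bound in \eqref{golden}.

\begin{thebibliography}{99}
\bibitem{AM} M. Aizenman and S. Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.} 157 (1993).
\bibitem{AW} M. Aizenman and S. Warzel. \emph{Random Operators}. Graduate Studies in Mathematics 168, AMS, 2015.
\bibitem{And} P. W. Anderson. Absence of diffusion in certain random lattices. \emph{Phys. Rev.} 109 (1958).
\bibitem{BBD} S. Bachmann, M. Butz and W. De Roeck. Disordered quantum wires: microscopic origins of the DMPK theory and Ohm's law. \emph{J. Stat. Phys.} 148 (2012).
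\bibitem{Bee} C. W. J. Beenakker. Random-matrix theory of quantum transport. \emph{Rev. Mod. Phys.} 69 (1997).
\bibitem{BB} C. W. J. Beenakker and M. B\"uttiker. Suppression of shot noise in metallic diffusive conductors. \emph{Phys. Rev. B} 46 (1992).
\bibitem{BDH} A. Black, R. Drogin and F. Hern\'andez. Self-consistent equations and quantum diffusion for the Anderson model. Preprint, 2025.
\bibitem{But} M. B\"uttiker. Role of quantum coherence in series resistors. \emph{Phys. Rev. B} 33 (1986).
\bibitem{CKS} E. Carlen, S. Kusuoka and D. Stroock. Upper bounds for symmetric Markov transition functions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 23 (1987).
\bibitem{Dor} O. N. Dorokhov. On the coexistence of localized and extended electronic states in the metallic phase. \emph{Solid State Commun.} 51 (1984).
\bibitem{DYYY} S. Dubova, F. Yang, H.-T. Yau and J. Yin. Delocalization of non-mean-field random matrices in dimensions $d\ge3$. Preprint, 2025.
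\bibitem{ESY} L. Erd\H{o}s, M. Salmhofer and H.-T. Yau. Quantum diffusion for the Anderson model in the scaling limit. \emph{Ann. Henri Poincar\'e} 8 (2007).
\bibitem{FSYY} J. Fan, B. Stone, F. Yang and J. Yin. Localization-delocalization transition for a random block matrix model at the edge. arXiv:2504.00512.
\bibitem{FS} J. Fr\"ohlich and T. Spencer. Absence of diffusion in the Anderson tight binding model for large disorder or low energy. \emph{Comm. Math. Phys.} 88 (1983).
\bibitem{Fu} H. Fu. Quantum diffusion and the block-size crossover in the block Anderson model. arXiv:2611.00598.
\bibitem{KS} R. Kyng and S. Sachdeva. Approximate Gaussian elimination for Laplacians: fast, sparse, and simple. \emph{Proc. FOCS}, 2016.
\bibitem{Llo} P. Lloyd. Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian. \emph{J. Phys. C} 2 (1969).
\bibitem{MT} R. Moser and G. Tardos. A constructive proof of the general Lov\'asz local lemma. \emph{J. ACM} 57 (2010).
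\bibitem{Nag} K. E. Nagaev. On the shot noise in dirty metal contacts. \emph{Phys. Lett. A} 169 (1992).
\bibitem{Naz} Yu. V. Nazarov. Limits of universality in disordered conductors. \emph{Phys. Rev. Lett.} 73 (1994).
\bibitem{OAI} OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, September 2026, github.com/openai/math.
\bibitem{Sab} C. Sabot. On a strange similarity between the $H^{2|2}$-model and the Anderson model with Cauchy potential. arXiv:2611.27863.
\bibitem{SYY} B. Stone, F. Yang and J. Yin. A random matrix model towards the quantum chaos transition conjecture. arXiv:2312.07297.
\bibitem{Tro} J. A. Tropp. Freedman's inequality for matrix martingales. \emph{Electron. Commun. Probab.} 16 (2011).
\bibitem{YY} H.-T. Yau and J. Yin. Delocalization of one-dimensional random band matrices. arXiv:2501.01718.
\end{thebibliography}
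\end{document}
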